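# Zhu's conjecture for $C_1$-cofinite and for quasi-lisse vertex operator algebras

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $V$ be a vertex operator algebra (VOA), $A(V)=V/O(V)$ its Zhu algebra, and $R_V=V/C_2(V)$ its Poisson algebra. Zhu [Z] conjectured that if $V$ is *rational* (all $\mathbb N$-gradable weak modules are semisimple), then $\dim R_V<\infty$.

**Previous results.** Li [L1] proved this for *regular* $V$, and more generally whenever $L_0$ is semisimple on all weak modules. Miyamoto [M] and Dong–Yu [DY] weakened the hypothesis, but their conditions still concern modules with no lower bound on weights. For $V$ of CFT type, regularity is equivalent to rationality together with $C_2$-cofiniteness [ABD]. Sun and Yang [SY] recently proved the conjecture for CFT-type VOAs generated in weight one and for OZ-type VOAs strongly generated in weight two.

We put no restriction on the weights of the generators. A module $M$ is *$C_1$-cofinite* if the span of the vectors $a_{(-1)}w$, with $a\in V_{>0}$ and $w\in M$, has finite codimension.

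**Theorem 1.** *Let $V$ be a rational, self-contragredient VOA of CFT type. If $V$ is strongly finitely generated and its simple ordinary modules are $C_1$-cofinite, then $V$ is $C_2$-cofinite, hence regular.*

If $V$ is holomorphic (rational, with $V$ its only simple module), every hypothesis except strong finite generation is automatic.

**Corollary.** *Every strongly finitely generated holomorphic VOA of CFT type is $C_2$-cofinite.*

On the way we remove $C_2$-cofiniteness from Zhu's modular invariance theorem, for which the condition was introduced. Earlier extensions [AK, AEL] concern quasi-lisse algebras.

**Theorem 2.** *Let $V$ be a strongly finitely generated rational VOA of CFT type, with simple modules $M^1,\dots,M^s$. The series $Z_i(v,\tau)=\operatorname{tr}_{M^i}o(v)q^{L_0-c/24}$ converge on the upper half-plane. There is a representation $\rho$ of $SL_2(\mathbb Z)$ such that, for all $v\in V_{[n]}$, the vector $(Z_i(v,\tau))_i$ transforms under $\rho$ with weight $n$.*

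A VOA is *quasi-lisse* if $R_V$ is finitely generated and $X_V=\operatorname{Specm}R_V$ has finitely many symplectic leaves [AK]. For these algebras much less than rationality suffices.

**Theorem 3.** *If $V$ is a quasi-lisse VOA, the surjection $R_V\to\operatorname{gr}A(V)$ has nilpotent kernel. In particular, $V$ is $C_2$-cofinite if and only if $\dim A(V)<\infty$, so Zhu's conjecture holds for $V$.*

This proves the conjectured equality $X_V=\operatorname{Specm}\operatorname{gr}A(V)$ (see [ALY, Ar]) for all quasi-lisse VOAs. Arakawa [Ar] proved it for admissible affine VOAs.

We do not prove Zhu's conjecture in full. The two finiteness hypotheses of Theorem 1 are necessary for its conclusion [L1, ABD]. For self-contragredient $V$ of CFT type, what remains open is exactly whether rationality implies them.

Sections 3–5 prove Theorems 1 and 2. Section 6 proves Theorem 3 and depends only on Section 2. The letter $C$ denotes constants that may change from line to line.

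## 2. Preliminaries

Write $Y(a,z)=\sum a_{(j)}z^{-j-1}$ and $\partial=L_{-1}$. For $a$ of weight $\Delta$, put $a_m=a_{(\Delta-1+m)}$. The level-$k$ subspace of a simple module is $M(k)$. We regard a character $x:R_V\to\mathbb C$ as a linear form on $V$.

If $V$ is rational, then $A(V)$ is finite-dimensional and semisimple, and the finitely many simple $\mathbb N$-gradable modules are ordinary [DLM1].

### Residues

In any vertex algebra $U$, put $a\langle f\rangle=\operatorname{Res}_uY(a,u)f(u)$. Then $a\langle f'\rangle=-(\partial a)\langle f\rangle$ and
$$[a\langle g\rangle,b\langle f\rangle]=\sum_{j\ge0}(a_{(j)}b)\langle fg^{(j)}/j!\rangle.\tag{1}$$
Let $g_0=e^u/(e^u-1)$ and $p_0=e^u/(e^u-1)^2$. Let $O^\flat(U)$ be the span of all $b\langle p_0\rangle v$.

As a rational function of $e^u$, the product $p_0g_0^{(j)}$ vanishes at $0$ and $\infty$ and has a single pole, of order $j+3$. It is therefore a combination of $p_0,p_0',\dots,p_0^{(j+1)}$, with coefficients read off from its polar part. Hence
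$$a\langle g_0\rangle b\langle p_0\rangle v=b\langle p_0\rangle a\langle g_0\rangle v+\sum_{j\ge0}\sum_{i\le j+1}c_{ij}\,\big(\partial^i(a_{(j)}b)\big)\langle p_0\rangle v,\qquad |c_{ij}|\le C^{j+1}.\tag{2}$$

### Zhu's identities

The following facts [Z, DLM2] do not use $C_2$-cofiniteness. The operators
$$Y[a,u]=Y(e^{uL_0}a,e^u-1)=\sum a_{[j]}u^{-j-1}$$
define a second VOA structure on $V$, with weight spaces $V_{[n]}$. It is isomorphic to the first by a map that preserves each $V_{\le n}$ and is the identity on $V_{\le n}/V_{<n}$. Primary vectors of $V_n$ lie in $V_{[n]}$.

Put $a[f]=\operatorname{Res}_uY[a,u]f(u)$. Then $O(V)$ is spanned by the vectors $b[p_0]v$, and $a_{[0]}b$ represents the commutator in $A(V)$.

Let $\wp=u^{-2}+\sum_{k\ge2}(2k-1)E_{2k}(\tau)u^{2k-2}$ be the Weierstrass function of the lattice $2\pi i(\mathbb Z+\mathbb Z\tau)$. At $q=0$ it equals $p_0+\frac1{12}$. As formal series, the trace functions satisfy
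$$Z(a_{[0]}v)=0,\qquad Z(a[\wp]v)=0,\tag{3}$$
$$Z(L[-2]v)=(q\partial_q+nE_2)Z(v)+\sum_{k\ge2}E_{2k}Z(L[2k-2]v)\qquad(v\in V_{[n]}).\tag{4}$$
Holomorphic solutions of (3) and (4) are preserved by $SL_2(\mathbb Z)$, acting with weight $n$ on $V_{[n]}$.

### A filtration

For a rational function $f(y)$, let $\operatorname{ord}f$ be its order of vanishing at $\infty$, and let $\operatorname{res}f$ be the coefficient of $y^{-1}$ there.

Suppose operators $a\{f\}$ act on a space $W$, for $a\in V$ and $f$ in a differential ring of rational functions. Suppose they are bilinear, satisfy (1), and have $\mathbf 1\{f\}=\operatorname{res}f$. Fix a complement $\mathfrak m$ of $\mathbb C\mathbf 1$ in $V$. Let $I_N$ be the span of the vectors
$$a^1\{f_1\}\cdots a^r\{f_r\}w,\qquad a^i\in\mathfrak m,\quad \operatorname{ord}f_i\ge1,\quad \sum_i\max(1,\operatorname{ord}f_i-1)\ge N.$$
Thus $I_N=W$ for $N\le0$. For all $b$ and $g$,
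$$b\{g\}I_N\subseteq I_{N+\operatorname{ord}g-1}.\tag{5}$$
This is clear if $\operatorname{ord}g\ge1$ or $r=0$. Otherwise commute $b\{g\}$ past $a^1\{f_1\}$ and induct on $r$, using $\operatorname{ord}(f_1g^{(j)})\ge\operatorname{ord}f_1+\operatorname{ord}g$.

## 3. Proof of Theorem 2

Fix finitely many homogeneous strong generators, of weights between $1$ and $\delta$. A *monomial* is a product of their modes $a_{(j)}$, $j<0$, applied to $\mathbf 1$.

A quantity depending on $n\ge2$ is *tame* if it is at most $\exp(n^C)$. A linear combination is tame if the sum of the absolute values of its coefficients is tame. A product of $n$ uniformly tame quantities is tame.

**Lemma 3.1.**

(a) *If $M$ is simple and $v$ is a monomial of weight at most $n$, then $|\operatorname{tr}_{M(k)}o(v)|\le\exp(n^C+C\sqrt k)$.*

(b) *If $u,v$ are monomials and $u,v,u_{(j)}v$ have weight at most $n$, then $u_{(j)}v$ is a tame combination of monomials.*

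*Proof.* In (a), call $a_m$ a creation mode if $m<0$. In (b), take $M=V$ and call $a_{(j)}$ a creation mode if $j<0$.

Consider words in the modes of the generators, applied to a fixed basis of $M(0)$. The *degree* $d$ of a word is the sum of the weights of its generators. Its *height* $H$ is the largest level it visits. Expanding normally ordered products gives:

$(*)$ A mode $M(k)\to M(k')$ of a monomial of weight at most $n$ is a combination of words of degree at most $n$ and height at most $H=\max(k,k')+n$, with coefficient sum at most $(H+2)^{Cn}$.

If a word contains a non-creation mode, move the rightmost one to the right end. This takes at most $d$ commutators. Each is expanded by (1) and $(*)$, with $n<2\delta$. The result is a combination of words of degree less than $d$ and height at most $H+3\delta$, with coefficient sum at most $(d+H+2)^C$. Induction on degree also shows that ordered creation words span $M$, so $\dim M(k)\le Ce^{C\sqrt k}$.

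For $K\ge2$, put $D=\delta(K+1)$. The class of words with $d\le D$ and $H\le K+3\delta(D-d)$ is closed under this rewriting. On it the coefficient sum is at most $K^A$, with $A$ independent of $K$. Define a norm by
$$\|w\|_K=\inf\sum_\alpha|c_\alpha|K^{A\deg\alpha},$$
where the infimum is over expressions of $w$ in creation words $\alpha$. By induction on $d$, every word in the class has norm at most $K^{Ad}$.

A creation word of level at most $K$ has degree at most $\delta K$. So a mode of a generator of weight $\Delta$, acting between levels at most $K$, has operator norm at most $K^{A\Delta}$. The mode in $(*)$ therefore has norm at most $K^{Cn}$ for $K=H+2$. This gives (b). It also gives (a), because a trace is bounded by dimension times norm, and $K^N\le(2N)!\,e^{\sqrt K}$. ∎

From now on in this section, monomials are formed in the square-bracket structure. Part (b) holds for them by isomorphism. Since
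$$a_{[j]}=\operatorname{Res}_zY((1+z)^{L_0-1}a,z)\log^j(1+z),$$
each is a tame combination of the earlier monomials. By (a), the traces converge. With $y=\operatorname{Im}\tau$, monomials of weight at most $n$ satisfy
$$|Z_i(v,\tau)|\le\exp(n^C+C|\tau|+C/y).\tag{6}$$

For monomials $b,v$, call $b[p_0]v$ a *relation* of size $\operatorname{wt}b+\operatorname{wt}v$. Choose $n_0$ with $V=V_{\le n_0}+O(V)$. Choose $C_0$ so that $V_{\le n_0+\delta}$ lies in the span of $V_{\le n_0}$ and the relations of size at most $C_0$.

**Lemma 3.2.** *A monomial of weight $n$ is a tame combination of monomials of weight at most $n_0$ and relations of size at most $n+C_0$.*

*Proof.* Induct on $n$, and write the monomial as $a_{[-1-k]}v$.

If $k\ge1$, it differs from $k^{-1}(a_{[-k]}\mathbf 1)[p_0]v$ by a tame combination of monomials of lower weight.

If $k=0$, it differs in the same way from $a[g_0]v$. Expand $v$ by induction. The operator $a[g_0]$ maps $V_{\le n_0}$ into $V_{\le n_0+\delta}$. By (2), it maps a relation to a tame combination of relations whose size is larger by at most $\operatorname{wt}a$.

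Each of the $n$ induction steps costs a tame factor. ∎

Choose $L[0]$-homogeneous $v_1,\dots,v_s$ giving a basis of $A(V)/[A(V),A(V)]$. Leading $q$-coefficients show that $\det(Z_i(v_j))\not\equiv0$.

Let $Z'$ be the transform of one of the $Z_i$ under $\tau\mapsto-1/\tau$. Let $U(v,\tau)$ be the determinant with rows indexed by $Z',Z_1,\dots,Z_s$ and columns by $v,v_1,\dots,v_s$. Then $U$ satisfies (3) and kills every $v_j$. We show that $U=0$.

For $y\ge1$, let $\mu_n$ be the maximum of $|U(v,\tau)|$ over monomials of weight at most $n$. By (6),
$$\mu_n\le\exp(n^C+C|\tau|^2/y).$$
The space $V_{\le n_0}$ lies in the span of the $v_j$, vectors $a_{[0]}b$, and finitely many relations. Moreover
$$U(b[p_0]v)=U\big(b[p_0+\tfrac1{12}-\wp]v\big),$$
and the $j$th Taylor coefficient of $p_0+\frac1{12}-\wp$ is at most $C^{j+1}|q|$. Lemma 3.2 now gives
$$\mu_n\le|q|\exp(n^C)\,\mu_{n+C}.$$
Iterating $m\ge2$ times yields, for fixed $v$,
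$$|U(v,\tau)|\le\exp(m^C+C|\tau|^2/y-2\pi my).$$
Taking $m$ near $y^\varepsilon$, for small $\varepsilon>0$, gives $|U(v,\tau)|\le C\exp(C|\tau|^2/y-y^{1+\varepsilon})$.

Choose $\theta<1$ with $\theta(1+\varepsilon)>2-\theta$. Put $\tau=i(1+\zeta+\zeta^\theta)$ for $\operatorname{Re}\zeta\ge0$. Then $y\ge1+\cos(\theta\pi/2)|\zeta|^\theta$, so
$$|U|\le C\exp(-|\zeta|^{\theta(1+\varepsilon)}/C),\qquad \theta(1+\varepsilon)>1.$$
The maximum principle applied to $Ue^{R\zeta}$, with $R\to\infty$, gives $U=0$.

Thus $Z'=\sum c_i(\tau)Z_i$ with meromorphic $c_i$. Equation (4) gives $\sum c_i'Z_i=0$, so the $c_i$ are constant. The span of the $Z_i$ is clearly invariant under $\tau\mapsto\tau+1$. This proves Theorem 2. ∎

## 4. Two-point functions are polynomial

Assume the hypotheses of Theorem 1, and fix a character $x$ of $R_V$.

**Proposition 4.1.** *Let $M$ be simple and let $\mathcal Y$ be an intertwining operator of type $\binom{V}{M\,M'}$. There is $C$ such that, for $w\in M(k)$ and $w'\in M'(k')$, the series $x(\lambda^{L_0}\mathcal Y(w,z)w')$ is a polynomial in $\lambda$ of degree at most $k+k'+C$.*

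Riesen [R] proved an analogous bound for finite-group orbifolds by a different method. Our proof combines differential equations as in [H1], Katz's use of $p$-curvature [K], and a fusion-rule argument in the spirit of Vafa [Va].

### Fusion products

The $C_1$-cofinite grading-restricted generalized modules of a VOA form a braided tensor category, in which $M_1\boxtimes M_2$ carries the universal intertwining operator [H2]. In our case these modules are the finite sums of simple modules. In particular, the fusion ring is commutative and associative.

For simple $M$ and $N$, the product $M'\boxtimes M$ contains $V$, so $M\boxtimes N\ne0$. By the symmetries of fusion rules [FHL], multiplication by $\sum_N[N]$ has a strictly positive matrix. Its Perron–Frobenius line is an ideal. The real fusion ring therefore contains an idempotent
$$e=\sum_Ne_N[N],\qquad e_N>0\text{ for all simple }N.\tag{7}$$

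### The connection

Place simple modules $M_0,\dots,M_k$ at the points $z_0=0,z_1,\dots,z_k$. The constructions below extend additively to direct sums. Put $\mathcal A=\mathbb C[z_i,(z_i-z_j)^{-1},\lambda]$.

For $f\in\mathcal A[y,(y-z_i)^{-1}]$, let $a\{f\}$ be the sum over $i$ of $\operatorname{Res}_uY(a,u)f(z_i+u)$ acting on $M_i$. Let $Q$ be the quotient of $\mathcal A\otimes\bigotimes M_i$ by the relations
$$a\{f\}w=(\operatorname{res}f)\lambda^\Delta x(a)w\qquad(a\in V_\Delta,\ \operatorname{ord}f\ge1).\tag{8}$$
For $f=(y-z_i)^{-1}$ this reads
$$a^{(i)}_{(-1)}w=\lambda^\Delta x(a)w+\sum_{j\ne i}\sum_{l\ge0}(z_i-z_j)^{-l-1}a^{(j)}_{(l)}w.\tag{9}$$
Compared with the left side, the first term has total level lower by $\Delta$, and the others have total level lower by $l+1$.

By $C_1$-cofiniteness, $Q$ is generated by finitely many homogeneous tensors. A tensor of total level $n$ is a combination of them with coefficients of degree at most $n$ in $\lambda$.

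The operators
$$\nabla_i=\partial_{z_i}+L_{-1}^{(i)}\quad(i\ge1),\qquad \nabla=\lambda\partial_\lambda+\sum_i\big(z_iL_{-1}^{(i)}+L_0^{(i)}\big)$$
commute. They descend to $Q$, because
$$[\nabla_i,a\{f\}]=a\{\partial_{z_i}f\},\qquad[\nabla,a\{f\}]=a\{(\Delta-1-y\partial_y+\lambda\partial_\lambda)f\}.$$
Put $E(M_0,\dots,M_k)=Q\otimes_{\mathcal A}\mathbb C(z_1,\dots,z_k,\lambda)$.

**Lemma 4.2.** *Along each divisor $z_i=z_j$, the space $E$ has a $\nabla$-stable lattice whose fibre is isomorphic, compatibly with $\nabla$, to the space $E'$ obtained by replacing $M_i,M_j$ with $M_i\boxtimes M_j$.*

*Proof.* Relabel the colliding points as $z_1=z_2+t$. Let $F$ be the field of rational functions in the remaining variables, including $\lambda$. Let $\mathcal Y$ be the universal intertwining operator for $M_1,M_2$.

*Step 1: recognizing the fusion product.* Place $M_1$ and $M_2$ at $1$ and $0$. Form the filtration $I_N$ of $M_1\otimes M_2$ with $\mathfrak m=V_{>0}$. By (9) with $\lambda=0$, the space $I_1^\perp$ is finite-dimensional. By (5), $\mathcal D=\bigcup I_N^\perp$ is stable under the transposes of all $a\{f\}$.

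Each element of $\mathcal D$ kills the image of $a\{f\}$ when $\operatorname{ord}f$ is large. This implies the compatibility condition of [HL, §13]. By the results there, $\mathcal D$ is a weak $V$-module under the contragredient action. Also, its simple ordinary submodules consist of functionals $\langle v',\mathcal Y(\cdot,1)\cdot\rangle$ with $v'\in(M_1\boxtimes M_2)'$.

For homogeneous $a\in V_{>0}$ and $j\ge1$, the transpose of $a\{y^{-j}\}$ lowers both $N$ and the $L_0$-eigenvalue. These operators carry any nonzero generalized eigenvector to a nonzero one in $I_1^\perp$. So the eigenvalues lie in finitely many sets $h+\mathbb N$. The sum of the generalized eigenspaces is then $\mathbb N$-gradable, hence semisimple, hence contained in $(M_1\boxtimes M_2)'$.

*Step 2: formal solutions.* Consider the $F[t]_{(t)}$-span of the vectors $t^{\ell(w)}w$ in $E$, where $\ell$ denotes total level. It is finitely generated by (9), and it is stable under $t\nabla_1$. So $t=0$ is a regular singularity. By integrability, its exponents are complex constants.

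The $F(t)$-linear maps
$$X:E\to\sum_{\gamma\in\mathbb C}t^\gamma F((t))[\log t],\qquad X\nabla_1=\partial_tX,$$
therefore form an $F$-space of dimension $\dim E$. A basis of this space gives an invertible solution matrix.

By the Jacobi identity, every $\eta\in(E')^*$ gives a solution
$$X(w_1\otimes w_2\otimes w)=\eta(\mathcal Y(w_1,t)w_2\otimes w).\tag{10}$$
The map $\eta\mapsto X$ is injective, since the coefficients of $\mathcal Y$ span $M_1\boxtimes M_2$.

*Step 3: every solution has the form (10).* Take $X$ with exponents in one class modulo $\mathbb Z$, and write
$$t^{\operatorname{wt}w_1+\operatorname{wt}w_2}X(w_1\otimes w_2\otimes w)=\sum_nX_n(w_1\otimes w_2;w)\,t^n.$$
By Step 2, $X_n(\cdot\,;w)=0$ when $\operatorname{Re}n+\ell(w)<-C$.

Let $f$ have poles only at $0$ and $1$, with $\operatorname{ord}f=j\ge1$, and let $a\in V_\Delta$ with $\Delta\ge1$. Apply (8) to $f((y-z_2)/t)$, which is $O(t^j)$ at the other points. This expresses $X_n(a\{f\}\,\cdot\,;w)$ through functionals $X_{n'}(\cdot\,;\tilde w)$ with
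$$n-n'\ge\Delta-1+j,\qquad \ell(\tilde w)\le\ell(w)+\Delta-1.$$
So $n+\ell(w)$ drops by at least $j$. It follows that $X_n(\cdot\,;w)$ kills $I_N$ for large $N$.

Horizontality says that $L_0X_n=(n+\partial_{\log t})X_n$. Apply Step 1 to each coefficient of $\log t$, after composing with $\mathbb C$-linear forms on $F$. We find that no logarithms occur and that $X_n(\cdot\,;w)\in F\otimes(M_1\boxtimes M_2)'_n$.

Thus (10) holds for some linear form $\eta$. The Jacobi identity and the relations (9) for $X$ show that $\eta$ satisfies (9). These relations imply (8), by partial fractions and by replacing $a$ with its derivatives. Hence $\eta\in(E')^*$.

*Step 4.* On each simple summand of $M_1\boxtimes M_2$, divide $\mathcal Y$ by its fractional power of $t$. By Steps 2 and 3, this gives an isomorphism $E\otimes F((t))\to E'\otimes F((t))$. It commutes with $\nabla$, by the commutator formulas for $L_{-1}$ and $L_0$. The preimage of $E'\otimes F[[t]]$ in $E$ is the required lattice. ∎

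**Lemma 4.3.** *For simple $M$ and $N$, the connection $\nabla$ on $E(M,N)$ is regular singular at $\lambda=\infty$.*

*Proof.* Fix $M$, and suppose this fails for some $N$. We use the standard consequence of the cyclic vector lemma [K, §11]. After a substitution $\lambda=u^l$, there are an integer $\sigma\ge1$ and bases of all the $E(M,N)$ in which
$$\nabla=\lambda\partial_\lambda+u^\sigma\big(B_N+O(u^{-1})\big),$$
where the matrices $B_N$ over $\mathbb C(z_1)$ are not all nilpotent. Since $e_N>0$, the Vandermonde determinant gives $m\ge1$ with
$$b:=\sum_Ne_N\operatorname{tr}B_N^m\ne0.$$

Consider the finitely many spaces $E(M_0,\dots,M_k)$ with $k\le3$ and simple $M_i$. Each has a $\nabla$-stable lattice along every prime divisor of $\operatorname{Spec}\mathbb C(\lambda)[z_1,\dots,z_k]$. On the diagonals this is Lemma 4.2, and elsewhere we use the image of $Q$. So each space has finitely many bases in which the denominators of the matrices of $\nabla$ have no common factor in $\mathbb C(\lambda)[z_1,\dots,z_k]$.

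All these matrices, the changes of basis, the isomorphisms of Lemma 4.2, the permutation isomorphisms and the numbers $e_N$ are defined over a finitely generated subring of $\mathbb C$. Reduce modulo a sufficiently general maximal ideal, with residue field $\mathbb F$ of large characteristic $p$. The denominators remain coprime, and $b$ remains nonzero.

The $p$-curvature $\Theta=\nabla^p-\nabla$ is linear over the function field. Put $P_{M_0,\dots,M_k}=\operatorname{tr}\Theta^m$. It has the following properties.

- It is a polynomial in the $z_i$ over $\mathbb F(\lambda)$, by coprimality of the denominators.
- It is a polynomial in $y_i=z_i^p$, since $\Theta$ commutes with the $\nabla_i$.
- Its degree in the $y_i$ is bounded independently of $p$. Indeed, the matrix of $\Theta$ has degree at most $p$ in the matrix of $\nabla$ and its $\lambda$-derivatives.
- On $z_i=z_j$ it equals the polynomial obtained by fusing $M_i$ and $M_j$, by Lemma 4.2.

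The element $\tilde e=\sum e_N^p[N]$ is idempotent over $\mathbb F$. Extend $P$ multilinearly, and put $P_k=P_{M,\tilde e,\dots,\tilde e}(y_1,\dots,y_k)$. These polynomials are symmetric and satisfy
$$P_3(y_1,y_2,y_2)=P_2(y_1,y_2),\qquad P_2(y,y)=P_1(y).$$
Differentiating along the diagonal in two ways gives
$$P_1'(y)=2\,\partial_1P_2(y,y),\qquad P_1'(y)=3\,\partial_1P_3(y,y,y)=3\,\partial_1P_2(y,y).$$
So $P_1'=0$. Since $\deg P_1<p$, we obtain $P_1=P_1(0)=P_{[M]\tilde e}$.

For $k=0$, the operator $\nabla=\lambda\partial_\lambda+L_0$ has a constant matrix in a homogeneous basis. Thus $P_1$ is independent of $\lambda$. But $\Theta=u^{p\sigma}(B_N^p+O(u^{-1}))$ on $E(M,N)$, so
$$P_1=u^{p\sigma m}\big(b^p+O(u^{-1})\big).$$
This is a contradiction. ∎

*Proof of Proposition 4.1.* The functional $x(\lambda^{L_0}\mathcal Y(w,z)w')$ satisfies (8) and intertwines $\nabla$ with $\lambda\partial_\lambda$. Up to powers of $z$, its values on the finitely many generators of $Q$ are power series in $\lambda z$.

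These series solve a system $\lambda\partial_\lambda X=AX$ with $A$ polynomial in $\lambda$, so they converge and are entire. By Lemma 4.3 they have polynomial growth, so they are polynomials. The degree bound noted after (9) finishes the proof. ∎

## 5. Proof of Theorem 1

The argument compares weights with orders of vanishing, as in Aoki's work on Fourier–Jacobi series [Ao]. It rests on the absence of modular forms of weight two.

**Lemma 5.1.** *Let $f_m$, $m\ge0$, be modular forms for $SL_2(\mathbb Z)$ of weight $k+2m$, not all zero. Suppose $\kappa\in\mathbb C$ and*
$$g_m:=\sum_i\binom mi\kappa^{m-i}f_i=O(q^{m/2-C})\quad\text{for all }m.$$
*Then $\kappa=0$.*

*Proof.* The Hankel determinant $\det(f_{i+j})_{0\le i,j<r}=\det(g_{i+j})$ has weight $kr+2r(r-1)$. It vanishes at the cusp to order at least $r(r-1)/2-Cr$. By the valence formula it is zero for all large $r$.

By Kronecker's theorem, $(f_m)$ satisfies a linear recurrence. Let its minimal polynomial be $P(T)=T^r+\gamma T^{r-1}+\cdots$, with $r\ge1$. Cramer's rule shows that $\gamma$ is a meromorphic modular form of weight $2$.

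If a linearly recurrent sequence lies in a discrete valuation ring, so do the coefficients of its minimal polynomial. Indeed, its shifts span a shift-stable module that embeds in a free module of rank $r$, by taking the first $r$ terms. Hence $\gamma$ is holomorphic on the upper half-plane.

The minimal polynomial of $(g_m)$ is $P(T-\kappa)$. Apply the same fact to $q^{C-m/2}g_m\in\mathbb C[[q^{1/2}]]$, with $C$ an integer. It gives $\gamma-r\kappa=O(q^{1/2})$. So $\gamma$ is a holomorphic modular form of weight $2$ with constant term $r\kappa$. Therefore $\kappa=0$. ∎

Suppose $R_V$ is infinite-dimensional. Being finitely generated, it has a character $x$ that is nonzero on $V_{>0}$.

The hypotheses of Theorem 1 pass to $V\otimes V$ [FHL, DMZ]. Replacing $(V,x)$ by $(V\otimes V,\ x\otimes(x\circ i^{L_0}))$, we may assume that $x(\omega)=0$.

### The vectors $\varphi_n$

Following Li [L1], we view $x$ as a vector in the completion of $V'\cong V$. Define $\varphi_n\in V_n$ by $(\varphi_n,v)=x(v)$ for $v\in V_n$, where the invariant form satisfies $(\mathbf 1,\mathbf 1)=1$. The adjoint formula gives, for $a\in V_\Delta$,
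$$a_{(j)}\varphi_n=0\quad(j\ge2\Delta),\qquad a_{(2\Delta-1)}\varphi_n=(-1)^\Delta x(a)\varphi_{n-\Delta}.$$
Since $x$ kills $\partial V$ and $\omega$, each $\varphi_n$ is primary. So $\varphi_n\in V_{[n]}$.

On each homogeneous component of $a$, the mode $a_{[j]}$ is $a_{(j)}$ plus higher modes. Hence, for $a\in V_{[\Delta]}$ with $\Delta\ge1$,
$$a_{[j]}\varphi_n=0\quad(j\ge2\Delta),\qquad a_{[2\Delta-1]}\varphi_n=\chi(a)\varphi_{n-\Delta}.\tag{11}$$
Here $\chi(a)$ is $(-1)^\Delta$ times the value of $x$ on the $V_\Delta$-component of $a$.

### Orders of vanishing

Let $\nu(v)$ be the least $k+k'$ such that $Y(v,1)$ has a nonzero component $M(k)\to M(k')$ for some simple $M$.

Skew-symmetry and adjunction [FHL] turn $Y_M$ into an intertwining operator $\mathcal Y$ of type $\binom V{M\,M'}$ with
$$(\mathcal Y(w,1)w',v)=\langle e^{L_1}w',Y(v,-1)e^{L_1}e^{\pi iL_0}w\rangle.$$
So Proposition 4.1 gives
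$$\nu(\varphi_n)\ge n-C.\tag{12}$$

Extend $a\mapsto a_m$ linearly. The Jacobi identity gives
$$Y(a[e^{mu}]v,1)=[a_m,Y(v,1)],$$
$$Y(a[g_0]v,1)=\sum_{m\le0}a_mY(v,1)+\sum_{m>0}Y(v,1)a_m.$$
Thus $a[e^{mu}]$ lowers $\nu$ by at most $|m|$, and $a[g_0]$ does not lower it. For $j\ge-1$, put
$$s_j=(e^u-1)^je^{-\lfloor j/2\rfloor u}=u^j+\cdots.$$
Then $a[s_j]$ lowers $\nu$ by at most $\lceil j/2\rceil$.

Let $\mathbf Z=(Z_i)_i$, take $v_1,\dots,v_s$ as in Section 3, and put
$$T(v)=\eta(\tau)^{2l}\det\big(\mathbf Z(v),\mathbf Z(v_2),\dots,\mathbf Z(v_s)\big),$$
where $\eta$ is Dedekind's function. Choose $l$ large and such that the character of $\eta^{2l}$ cancels $\det\rho$. Then $T\ne0$, $T$ satisfies (3), and $T(v)=O(q^{\nu(v)/2})$. By Theorem 2, there is a fixed $k_0$ such that $T$ maps $V_{[N]}$ to modular forms of weight $N+k_0$.

### Bounding the excess

A *word* is now a product $\alpha=a^1_{[j_1]}\cdots a^r_{[j_r]}$ with $a^i\in V_{[\Delta_i]}$ and $\Delta_i\ge1$. Its degree is $d=\sum\Delta_i$. Permuting its letters changes it by words of lower degree.

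Call $n-d$ the *excess* of $\alpha\varphi_n$. Since $\varphi_0=\mathbf 1$, some $T(\alpha\varphi_n)$ is nonzero. We claim that the excess is bounded above on such terms.

Fix $n$, and take $d$ minimal with $T(\alpha\varphi_n)\ne0$. Then the letters of $\alpha$ may be permuted freely. Moving a letter to the right and using (11) shows that $j_i\le2\Delta_i-1$.

Keeping the $a^i$ fixed, take $\sum j_i$ maximal. Suppose some $j_i\le-2$. Move that letter to the left and apply $T(a^i[\wp^{(-2-j_i)}]v)=0$, which follows from (3). This replaces $j_i$ by larger indices, contradicting maximality. So all $j_i\ge-1$.

Maximality also shows that replacing $\alpha$ by $\tilde\alpha=\prod a^i[s_{j_i}]$ does not change $T(\alpha\varphi_n)$.

Put $J=\sum\lceil j_i/2\rceil$, so that $J\le d$. By (12), $T(\alpha\varphi_n)$ vanishes to order at least $(n-J-C)/2$. Its weight is
$$n+d-\sum(j_i+1)+k_0\le n+d-2J+k_0.$$
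The valence formula gives $6(n-J)\le n+d-2J+C$. Hence $5n\le d+4J+C\le5d+C$, which proves the claim.

### The contradiction

Fix $n$ and $a^1,\dots,a^r$ realizing the maximal excess. Letters may be permuted freely in every term of that excess.

Since $x$ is multiplicative and nonzero on $V_{>0}$, there is $a\in V_{[\Delta]}$ with $\Delta\ge2$ and $\chi(a)\ne0$. Put
$$f_m=T\big(\alpha\,(a_{[2\Delta-3]})^m\varphi_{n+m\Delta}\big).$$
These terms all have maximal excess, and $f_m$ has weight $k+2m$ for some $k$.

Choose $\sum j_i$ maximal subject to the sequence $(f_m)$ being nonzero. As above, all $j_i\ge-1$, and $\tilde\alpha$ may replace $\alpha$ in every $f_m$. Let
$$h(u)=\sinh u\,\big(2\sinh(u/2)\big)^{2\Delta-4}=u^{2\Delta-3}+\tfrac{\Delta}{12}u^{2\Delta-1}+O(u^{2\Delta+1}).$$
Permuting letters and using (11), we obtain
$$g_m:=T\big(\tilde\alpha\,a[h]^m\varphi_{n+m\Delta}\big)=\sum_i\binom mi\kappa^{m-i}f_i,\qquad\kappa=\frac{\Delta\chi(a)}{12}\ne0.$$

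On the other hand, $h$ is a combination of the functions $e^{ju}$ with $|j|\le\Delta-1$. So (12) gives
$$\nu\big(\tilde\alpha\,a[h]^m\varphi_{n+m\Delta}\big)\ge m\Delta-m(\Delta-1)-C=m-C.$$
Thus $g_m=O(q^{m/2-C})$, contradicting Lemma 5.1. Therefore $V$ is $C_2$-cofinite, and it is regular by [ABD]. ∎

## 6. Proof of Theorem 3

We complete $V$ at a point of $X_V$ and give the completion a new grading. This is in the spirit of the free-field realizations of [BMR]. We first prove a nonvanishing lemma, whose idea comes from the construction of twisted modules in [DLM2].

**Lemma 6.1.** *Let $W=\bigoplus_{r\in\mathbb R}W_r\ne0$ be a graded vertex algebra with every $W_{\le r}$ finite-dimensional. If $R_W/(W_{1/2})$ is finite-dimensional, then $O^\flat(W)\ne W$.*

*Proof.* Put $\psi(v)=\operatorname{tr}_WY(v,1)q^{\deg}$, a formal series with real exponents. It vanishes on vectors of non-integral degree, and $\psi(\mathbf 1)\ne0$.

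Fix $a\in W_\Delta$ and a homogeneous $b$. Put $f(z)=z^{\lfloor\Delta\rfloor}(z-1)^{-j}$, where either $j=2$, or $j=1$ and $\Delta=\frac12$. Set
$$f_n(z)=q^{n(1-\Delta)}f(q^nz),\qquad F=\sum_{n\in\mathbb Z}f_n.$$
Expand $f_n$ at $0$ for $n>0$ and at $\infty$ for $n<0$. The sum converges $q$-adically, because $0<\lfloor\Delta\rfloor+1-\Delta<j$.

Define
$$A(z^m)=\operatorname{tr}a_{(m)}Y(b,1)q^{\deg},\qquad B(z^m)=\operatorname{tr}Y(b,1)a_{(m)}q^{\deg}.$$
The Jacobi identity gives $\psi(a\langle f_n(1+u)\rangle b)=A(f_n)-B(f_n)$. Here $f_0$ is expanded at $\infty$ in $A$ and at $0$ in $B$. Cyclicity of the trace gives $A(f_{n+1})=B(f_n)$. The sum over $n$ telescopes, so
$$\psi\big(a\langle F(1+u)\rangle b\big)=0.\tag{13}$$

Now put $q=e^{-\beta}$ with $\beta>0$, and let $G(u)=\beta^jF(1+\beta u)=u^{-j}+\cdots$. As $\beta\to0$, dominated convergence gives
$$G\to\sum_n(u-n)^{-2}=\frac{\pi^2}{\sin^2\pi u}\quad(j=2),\qquad G\to\pi\cot\pi u\quad(j=1).$$
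For $j=1$ we pair the terms $n$ and $-n$. The convergence is uniform on $|u|=\frac12$, so the Laurent coefficients converge.

Let $\mathcal O$ be the algebra of functions of $\beta$ generated by the Laurent coefficients of all these $G$. The limit $\beta\to0$ is a homomorphism $\epsilon:\mathcal O\to\mathbb C$. Each element of $\mathcal O$ is uniquely a polynomial in $\beta$ whose coefficients are convergent $q$-series. So $\mathcal O$ embeds in the domain of Laurent polynomials in $\beta$ over formal $q$-series.

Let $H$ be the quotient of $\mathcal O\otimes W$ by all $a\langle G\rangle b$. The leading terms of these relations are all $a_{(-2)}b$, together with $a_{(-1)}b$ for $a\in W_{1/2}$. By hypothesis and induction on degree, $H$ is finitely generated.

By (13), the map $v\mapsto\beta^{\deg v}\psi(v)$ induces a nonzero map from $H$ to a torsion-free $\mathcal O$-module. So $H$ is faithful, and Nakayama's lemma gives $H\otimes_\epsilon\mathbb C\ne0$.

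Thus the vectors $a\langle\pi^2/\sin^2\pi u\rangle b$ do not span $W$. Since $\pi^2/\sin^2\pi u=(2\pi i)^2p_0(2\pi iu)$, rescaling by the grading proves the lemma. ∎

Let $V$ be quasi-lisse and put $R=R_V$. The smooth points of $X_V$ at which the Poisson bivector is nondegenerate are dense. Fix such a point $x$, with maximal ideal $m\subset R$ and preimage $\mathfrak m\subset V$. It suffices to show that $x$ kills the kernel of $R\to\operatorname{gr}A(V)$.

### A new grading

By nondegeneracy, there is $h\in R$ such that the derivation $D=L_0+\{h,\cdot\}$ vanishes at $x$. It satisfies
$$D\{a,b\}=\{Da,b\}+\{a,Db\}-\{a,b\}.$$
So $D-\frac12$ acts on the cotangent space $T_x^*$ of the reduced variety as an element of the symplectic Lie algebra. Changing $h$ by an element of $m^2$, we arrange that $D=\frac12$ on $T_x^*$.

Lift $h$ to $V$ and put $D=L_0+h_{(0)}$. Then $DV\subseteq\mathfrak m$ and
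$$D(a_{(n)}b)=(Da)_{(n)}b+a_{(n)}Db-(n+1)a_{(n)}b.\tag{14}$$
Form the filtration $I_N$ of $V$ from $\mathfrak m$ and the operators $a\{y^n\}=a_{(n)}$. It is stable under $D$ and $\partial$, and $I_1=\mathfrak m$.

Let $F^pV$ be Li's filtration. The algebra $S=\operatorname{gr}^FV$ is commutative and is generated by $R$ as a differential algebra [L2]. Put $\mathfrak a=m+S_{>0}$. We have $F^NV\subseteq I_N$, and $\operatorname{gr}(V/I_N)$ is a $D$-equivariant quotient of $S/(\mathfrak a^N+S_{\ge N})$. In particular, $V/I_N$ is finite-dimensional.

The algebra $\operatorname{gr}_{\mathfrak a}S$ is generated by the elements $\partial^j\xi$, where $\xi$ runs over a generalized eigenbasis of $m/m^2$. If $\xi$ has eigenvalue $\mu$, then $\partial^j\xi$ has eigenvalue $\mu+j$. If $\mu\ne\frac12$, then $\xi$ has a nilpotent representative. In that case every $\partial^j\xi$ is nilpotent, since derivations preserve the nilradical.

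It follows that, for each $r$, the generalized eigenspaces of $\operatorname{gr}_{\mathfrak a}S$ with real part at most $r$ have finite total dimension. Therefore
$$\varprojlim V/I_N=\prod_{r\in\mathbb R}W_r,$$
where $W_r$ collects the eigenvalues with real part $r$, and each $W_{\le r}$ is finite-dimensional. Put $W=\bigoplus W_r$, with projections $\pi_r:V\to W_r$.

By (5), $a_{(n)}I_N\subseteq I_{N-n-1}$. Skew-symmetry and $\partial^jV\subseteq I_j$ then give $(I_N)_{(n)}a\subseteq I_{\lfloor(N-n-1)/2\rfloor}$. So all products extend continuously to the limit.

Modulo $I_N$, each Borcherds identity has boundedly many terms, so it also passes to the limit. By (14), $W$ is a nonzero graded vertex algebra, and
$$\pi_r(a_{(n)}b)=\sum_{r'+r''=r+n+1}\pi_{r'}(a)_{(n)}\pi_{r''}(b),\tag{15}$$
where the sum is finite.

The $m$-adic completion decomposes in the same way, as $\hat R=\prod\hat R_r$. By (15), the projections induce a graded algebra map $\hat R\to\prod(R_W)_r$ that is surjective in each degree.

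The maximal ideal of $\hat R$ is generated by $\hat R_{1/2}$ and nilpotent elements. So $\hat R/(\hat R_{1/2})$ is finite-dimensional, and hence so is $R_W/(W_{1/2})$. Lemma 6.1 gives $O^\flat(W)\ne W$.

### Conclusion

Suppose $f\in V_n$ maps to zero in $\operatorname{gr}A(V)$ and $x(f)\ne0$. By Zhu's isomorphism, $f+f'\in O^\flat(V)$ for some $f'\in V_{<n}$.

Define $\Phi:V\to W$ by $\Phi(v)=\pi_{k-n}(v)$ for $v\in V_k$. For homogeneous $a$ and $b$, equation (15) gives
$$\Phi(a\langle p_0\rangle b)=\sum_{r'+r''=\operatorname{wt}a+\operatorname{wt}b-n}\pi_{r'}(a)\langle p_0\rangle\pi_{r''}(b).$$
So $O^\flat(W)$ contains $\Phi(f+f')$, which is $\pi_0(f)$ plus terms of negative degree.

The character $x$ kills $\hat R_r$ for $r\ne0$. So the degree-zero component of $f$ is a unit of the local ring $\hat R$, and $\pi_0(f)$ is a unit of $R_W$.

The leading terms of elements of $O^\flat(W)$ span a subspace containing $C_2(W)$. By (2), this subspace is stable under every $a_{(-1)}$. It contains a unit of $R_W$, so it equals $W$. Induction on degree gives $O^\flat(W)=W$, a contradiction.

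The kernel of $R\to\operatorname{gr}A(V)$ thus vanishes on a dense subset of $X_V$. Since $R$ is finitely generated, the kernel is nilpotent. In particular, $R$ is finite-dimensional exactly when $A(V)$ is. ∎
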